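\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Av}{\mathbb A}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\Mk}{\mathcal M}
\newcommand{\Nk}{\mathcal N}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Pk}{\mathcal P}
\newcommand{\Fk}{\mathcal F}
\newcommand{\Ek}{\mathcal E}
\newcommand{\Sk}{\mathcal S}
\newcommand{\Uk}{\mathcal U}
\newcommand{\sys}{\mathfrak s}
\newcommand{\om}{\omega}
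\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The H\"older property on an individual surface]{The H\"older Property for the Spectrum of Translation Flows on an Individual Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the directional flows on an arbitrary translation surface of genus at least two. For all directions outside a set of Hausdorff dimension less than one, we bound the modulus of continuity of the spectral measures of Lipschitz functions from above and from below. Both bounds are expressed through the rate at which integer cohomology classes approximate the tautological plane, and they give a necessary and sufficient condition for the H\"older property. The condition holds on non-arithmetic Veech surfaces, which solves a problem of Forni. It holds almost surely for every $\SL$-invariant probability measure, and it fails on a residual subset of every stratum. The proof combines a variational estimate of spectral measures, expansion of the Hodge norm, and a counting argument of Erd\H{o}s--Kahane type.
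\end{abstract}

\maketitle

\section{Introduction}

\subsection{Directional flows and their spectrum}
Consider a holomorphic one-form $\om$ on a closed surface $M$ of genus $g\ge2$, normalized to have area one. Away from the zeros we write $\om=dx+i\,dy$. A direction $\theta$ determines a constant unit vector field $Z_\theta$ and an area-preserving flow $h_t^\theta$. The spectral measure $\sigma_f$ of $f\in L^2(M)$ is given by
$$
\langle f\circ h^\theta_t,f\rangle=\int_\R e^{2\pi i\lam t}\,d\sigma_f(\lam).
$$
None of these flows is mixing \cite{Kat}, and on every surface almost all of them are uniquely ergodic \cite{KMS}. Weak mixing in almost every direction was proved by Avila and Forni \cite{AF} for Masur--Veech typical surfaces, by Avila and Delecroix \cite{AD} for non-arithmetic Veech surfaces, and by Arana-Herrera, Chaika and Forni \cite{ACF} for every surface without an affine factor map to the circle.

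The quantitative theory covers less. Motivated by a question of Sinai, Bufetov and Solomyak \cite{BS1} showed that for almost every surface in the stratum $\mathcal H(2)$ the spectral measures of Lipschitz functions are H\"older on compact sets of nonzero frequencies. Forni \cite{F2}, and then Bufetov and Solomyak \cite{BS2}, extended this to almost every surface in any stratum, and in any orbit closure of rank at least two. These theorems do not apply to a prescribed surface, nor to orbit closures of rank one. Forni \cite[Problem 2.23]{F3} singled out the case of non-arithmetic Veech surfaces. His question is a special case of the following.

\medskip
{\bf Problem.} {\it Given a translation surface, find the modulus of continuity of the spectral measures in a typical direction. In particular, decide whether they are H\"older.}

\subsection{Formulation of the main result}
Let $\Lam=H^1(M;\Z)$, and let $\|\cdot\|$ be the Hodge norm on $H^1(M;\R)$. The {\em tautological plane} $T$ is spanned by $\bx=[dx]$ and $\by=[dy]$; we identify its elements with one-forms having constant coefficients. Write $v=v^\parallel+v^\perp$ for the decomposition along $T\oplus T^\perp$.

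Each $m\in\Lam\cap T$ defines a function $e_m(p)=\exp(2\pi i\int_{p_0}^pm)$, which is an eigenfunction of all the flows $h^\theta_t$. Let $\Pk\subset L^2(M)$ be the closed span of these functions. The weakly mixing case of \cite{ACF} is $\Lam\cap T=\{0\}$, and then $\Pk$ consists of the constants. For $0<B\le\infty$ the {\em spectral modulus of continuity} is
$$
\varpi_\theta(r,B)=\sup\bigl\{\sigma_f([\lam-r,\lam+r]):\ f\perp\Pk,\ \|f\|_\Lip\le1,\ \lam\in\R,\ |\lam|\le B\bigr\},
$$
where $\|f\|_\Lip$ is the sum of $\sup|f|$ and the Lipschitz constant of $f$ in the flat metric.

To measure how well $\Lam$ approximates $T$, put $|v|_r=\max\{\|v\|,\|v^\perp\|/r\}$ for $0<r\le1$, and
\begin{align*}
q_1(r)&=\min\{|n|_r:\ n\in\Lam\setminus T\},\\
q_2(r)&=\min\bigl\{\max(|n|_r,|n'|_r):\ n\in\Lam\setminus T\text{ and }n'\in\Lam\text{ are linearly independent}\bigr\}.
\end{align*}
These functions are non-increasing, tend to infinity as $r\to0$, and satisfy $q_1(r)\le q_2(r)\le C/r$.

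\begin{theorem}\label{main}
For every $g\ge2$ there is $\gamma=\gamma(g)\in(0,1)$ with the following property. For every $(M,\om)$ of genus $g$ there are $B_0>0$ and a set of directions $E$, with $\dim_HE\le1-\gamma$, such that for $\theta\notin E$, $B_0\le B<\infty$ and $0<r<1$,
\begin{align}
C^{-1}q_1(r)^{-6}&\le\varpi_\theta(r,\infty)\le C\,q_1(r^\gamma)^{-\gamma},\label{glob}\\
C^{-1}q_2(r)^{-12}&\le\varpi_\theta(r,B)\le C\,q_2(r^\gamma)^{-\gamma},\label{loc}
\end{align}
where $C=C(\om,\theta,B)$. If $\Lam\cap T=\{0\}$, the lower bounds hold in every direction.
\end{theorem}

By the {\em uniform H\"older property} with exponent $\alpha\in(0,1]$ we mean the estimate
\begin{equation}\label{holder}
\sigma_f([\lam-r,\lam+r])\le C(\om,\theta)\,\|f\|_\Lip^2\,r^\alpha\qquad\text{for all }f\perp\Pk,\ \lam\in\R,\ r>0.
\end{equation}
Let $\chi_i=\liminf_{r\to0}\log q_i(r)/\log(1/r)$.

\begin{corollary}\label{cor-iff}
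For $\theta\notin E$, the optimal H\"older exponent $\liminf_{r\to0}\log\varpi_\theta(r,B)/\log r$ lies in $[\gamma^2\chi_1,6\chi_1]$ if $B=\infty$, and in $[\gamma^2\chi_2,12\chi_2]$ if $B_0\le B<\infty$. If $\Lam\cap T=\{0\}$, the following are equivalent:
\begin{enumerate}
\item[(i)] the uniform H\"older property holds in some direction;
\item[(ii)] it holds in every direction $\theta\notin E$;
\item[(iii)] there are $c>0$ and $\tau\ge0$ such that
\begin{equation}\label{dioph}
\|n^\perp\|\ge c\|n\|^{-\tau}\qquad\text{for all }n\in\Lam\setminus T.
\end{equation}
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor-ex}
The estimate \eqref{holder} holds for all $\theta\notin E$, with $\alpha=\gamma^2/(2g+1)$, on
\begin{enumerate}
\item[(i)] every surface whose orbit closure has rank one, in particular every Veech surface;
\item[(ii)] almost every surface for any ergodic $\SL$-invariant probability measure.
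\end{enumerate}
It holds with $\alpha=\gamma^2/d$ whenever $T$ is defined over a number field of degree $d$.
\end{corollary}

On a non-arithmetic Veech surface $\Pk$ reduces to the constants \cite{AD}. Thus (i), together with the next corollary, solves Forni's problem. It applies to the billiard in a regular polygon with five, or at least seven, sides. By rotation invariance and Fubini's theorem, (ii) contains the H\"older estimates for Masur--Veech measures in \cite{BS1,F2,BS2}. The last assertion covers all rational billiards whose vertices have algebraic coordinates.

\begin{corollary}\label{cor-mix}
Suppose that \eqref{dioph} holds, and let $\alpha=\gamma^2/(1+\tau)$. For almost every $\theta$ there is $C$ such that, for $f\perp\Pk$ with $\|f\|_\Lip\le1$ and $R\ge1$,
$$
\frac1R\int_0^R|\langle f\circ h_t^\theta,f'\rangle|^2dt\le C\|f'\|_2^2\,R^{-\alpha},\qquad
\Bigl|\int_0^Re^{-2\pi i\lam t}f(h^\theta_tp)\,dt\Bigr|\le CR^{1-\alpha/5}.
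$$
Here $f'\in L^2(M)$ and $\lam\in\R$ are arbitrary, and $p$ is any point whose forward orbit avoids the zeros of $\om$.
\end{corollary}

\begin{corollary}\label{cor-all}
{\rm(i)} On every surface and for every $\theta\notin E$, the spectrum in $\Pk^\perp$ is continuous. Moreover, there are $\gamma'=\gamma'(g)>0$ and a sequence of radii $r\to0$, depending only on $\om$, along which $\varpi_\theta(r,B)=O(r^{\gamma'})$ for every finite $B$.

{\rm(ii)} Every stratum contains a residual set of surfaces with $\Lam\cap T=\{0\}$ and $\chi_2=0$. They are weakly mixing in almost every direction, but in no direction is $\varpi_\theta(r,B_0)$ bounded by a constant times a positive power of $r$.
\end{corollary}

Part (i) recovers the weak mixing theorem of \cite{ACF} and shows that its exceptional set has dimension less than one. For Veech surfaces this dimension bound is due to \cite{AD}.

We determine the optimal H\"older exponent only up to a factor depending on the genus. Its exact value, asked for in \cite{BS1}, is not found here. Our constant $\gamma(g)$ comes from compactness arguments and is not explicit.

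Section 2 collects the background. Section 3 bounds spectral measures in terms of the number of times at which the class $\lam\by$ is far from $\Lam\setminus T$ along the Teichm\"uller geodesic. Section 4 states the Diophantine theorem which supplies such times, and Sections 5--9 prove it. The upper bounds of Theorem~\ref{main} are derived in Section 10, the lower bounds and the corollaries in Section 11.

\subsection{General remarks}
The role of the distance from $\lam\by$ to $\Lam$ goes back to Veech \cite{Ve}. Quantitative forms of his criterion appear in \cite{BS1,F2,BS2,AFS}, and the frequency $\lam=0$ on an arbitrary surface is treated in \cite{AtF}. Section 3 is a variant of Forni's argument \cite{F2} on the variation of the twisted Hodge norm.

In \cite{BS1,F2,BS2} the bad parameters are counted by the method of Erd\H{o}s \cite{Er} and Kahane \cite{Kah}, with the vertical foliation fixed and the class $\by$ varying. On a given surface only the direction can vary. From \cite{AD,CF,ACF} we take the idea of using the expansion of the Hodge norm on $T^\perp$. In particular, it is observed in \cite{ACF} that the component of $n-\lam\by$ in $T^\perp$ is independent of $\lam$, and that one may restrict attention to a sum of Galois conjugate subbundles. In \cite{AD,ACF}, rigidity arguments restrict the lattice points that can accompany a true eigenvalue. For a H\"older bound one has to allow the lattice point $n$ to change at a positive proportion of times. After each change $n^\perp$ might be so small that its expansion goes unnoticed for a long time.

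The new step, in Sections 7 and 8, deals with this. We follow such a point $n$ backwards in time. If few lattice points near it are as close to $T$, then its later arrival at $\lam\by$ is improbable. If many are, they span a rational plane close to $T$, and that plane can be followed back to the original surface. The passage from vectors to planes is in the spirit of the non-divergence estimates of \cite{EMMo}. The Erd\H{o}s--Kahane count is then applied to rules for predicting $\lam$ from the digits of the direction.

\section{Preliminaries}

\subsection{The Hodge norm}
The group $\SL$ acts on translation surfaces through its linear action on the pair $(dx,dy)$. We use the rotations $\mathsf r_\vartheta$ and the matrices
$$
a_t=\begin{pmatrix}2^t&0\\0&2^{-t}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.
$$
All surfaces $X=G\om$, $G\in\SL$, share the space $M$, the area form, and the objects $\Lam$, $T$, $\Pk$. The Hodge norm $\|v\|_X$ is the least $L^2$ norm on $X$ of a closed form in the class $v$; the minimum is attained by the harmonic form. The real and imaginary parts of $G\om$ form an orthonormal basis of $T$. The orthogonal complement $T^\perp$ is also the complement for the intersection form, so it does not depend on $G$.

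The next two lemmas are versions of Forni's variational formulas \cite{F1}.

\begin{lemma}\label{gap}
We have $\|G\|^{-1}\|v\|_X\le\|v\|_{GX}\le\|G\|\,\|v\|_X$. For every compact subset of a stratum there is $c>0$ such that $2\|v\|_{a_1X}\ge(1+c)\|v\|_X$ for $X$ in this set and $v\in T^\perp$.
\end{lemma}

\begin{proof}
The matrix $G$ changes the pointwise norm of a one-form by a factor of at most $\|G\|=\|G^{-1}\|$, and preserves area. If $\|v\|_X=2\|v\|_{a_1X}$, the harmonic representative of $v$ on $a_1X$ must be a multiple of $dx$ at every point. Being closed and coclosed, it is a constant multiple, so $v\in T$. Compactness gives the uniform gap.
\end{proof}

For $v\ne0$ put $F(X,v)=\|v\|_X^{-1}$. For a function $\Phi$ of $X$, or of $(X,v)$, let $\Av_t\Phi$ be its average over the surfaces $a_t\mathsf r_\vartheta X$, $0\le\vartheta<2\pi$, with $v$ fixed.

\begin{lemma}\label{super}
We have $\Av_t(F^2)\le F^2$, and $\Av_tF$ is non-increasing in $t\ge0$. If $\Av_tF(X,v)=F(X,v)$ for some $t>0$, then $\|v\|_{GX}$ is independent of $G$.
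\end{lemma}

\begin{proof}
The complex structures of the surfaces $GX$ form a holomorphic family over a disc, and the $\Av_t$ are the averages over the circles about its center. Choose a real symplectic basis $A_1,\dots,A_g,B_1,\dots,B_g$ of homology with $A_1$ Poincar\'e dual to $v$. The period matrix $\Omega(z)$ is holomorphic on the disc. A holomorphic form $\psi$ with vector of $A$-periods $c$ satisfies $\frac i2\int\psi\wedge\bar\psi=\langle\operatorname{Im}\Omega(z)c,c\rangle$. The Hodge norm of $v$ is the maximum of $|c_1|$ over the forms for which this quantity equals one. Hence
$$
F^2=\min\bigl\{\langle\operatorname{Im}\Omega(z)c,c\rangle:\ c\in\C^g,\ c_1=1\bigr\}.
$$
As a minimum of harmonic functions, $F^2$ is superharmonic, and so is $F$. This proves the first two claims. If $\Av_tF=F$ at $(X,v)$, then for $t'\le t$ equality holds in $\Av_{t'}F\le(\Av_{t'}F^2)^{1/2}\le F$. So $F$ is constant near the center of the disc, and everywhere by real analyticity.
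\end{proof}

\subsection{Affine invariant submanifolds}
As usual, we replace each stratum of area one surfaces by a finite cover without orbifold points. We use the following results.

\smallskip
{\bf(F1)} \cite{EM}, \cite[Theorems 2.1 and 2.2]{EMM}. Orbit closures are affine invariant submanifolds, and every closed $\SL$-invariant set is a finite union of them. Every ergodic invariant probability measure is the affine measure of such a submanifold $\Mk$; it is of Lebesgue class in period coordinates. The self-intersection set of $\Mk$ is closed, invariant and of measure zero.

\smallskip
{\bf(F2)} \cite[Proposition 2.13]{EMM}, summed over the components of $\Nk$. If $\Nk$ is a finite, possibly empty, union of affine invariant submanifolds, there is a rotation-invariant function $V\ge1$ on its complement with these properties. The sublevel sets of $V$ are relatively compact in the complement of $\Nk$. The ratio $V(GX)/V(X)$ is bounded when $G$ stays in a compact set. There is $b\ge1$ such that, for every $c>0$, we have $\Av_tV\le cV+b$ for all large $t$.

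\smallskip
{\bf(F3)} \cite[Theorems 1.1 and 1.5]{Wr}. The tangent space of the cone over $\Mk$ projects, in absolute cohomology, onto the complexification of a real subspace $U\supset T$. (Rank one means $U=T$.) The space $U$ is defined over a real number field of degree at most $g$. The sum of its Galois conjugates is a flat subbundle defined over $\mathbb Q$. We denote the real points of this sum by $H_\Mk$.

\smallskip
{\bf(F4)} \cite[Corollary 1.3]{Fi}. With respect to the affine measure, the Kontsevich--Zorich cocycle has no zero Lyapunov exponent on $H_\Mk$.

\subsection{Test functions}
Let $W^{1,2}(M)$ be the closure of the Lipschitz functions in the norm $\|w\|_2+\|\nabla w\|_2$. This space lies in the domain of the generator of each directional flow, which acts on it as the skew-symmetric operator $Z_\theta$. By the spectral theorem,
\begin{equation}\label{moment}
\|(Z_\theta-2\pi i\lam)w\|_2^2=4\pi^2\int|\lam'-\lam|^2\,d\sigma_w(\lam').
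\end{equation}
The functions $e_m$ are joint eigenfunctions of $\partial_x,\partial_y$ with distinct pairs of eigenvalues, so they are orthonormal. The orthogonal projection $\Pi$ onto $\Pk$ commutes with all directional flows.

\section{Estimating spectral measures}

In this section $\sigma_f$ refers to the vertical flow of $\om$.

\begin{defi}
Let $\Kk$ be a compact subset of the stratum and $\eps>0$. An integer $k\ge1$ is {\bf $(\Kk,\eps)$-good} for $(\om,\lam)$ if $a_k\om\in\Kk$ and $\|n-\lam\by\|_{a_k\om}\ge\eps$ for all $n\in\Lam\setminus T$.
\end{defi}

\begin{prop}\label{crit}
There is $c_0=c_0(\Kk,\eps)>0$ with the following property. If at least $P$ integers in $[1,N]$ are $(\Kk,\eps)$-good for $(\om,\lam)$, then
$$
\sigma_f([\lam-4^{-N},\lam+4^{-N}])\le C\,2^{-c_0P}\|f\|_\Lip^2\qquad\text{for all }f\perp\Pk,
$$
where $C$ is an absolute constant.
\end{prop}

We first prove an estimate on a single surface.

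\begin{lemma}\label{necas}
Let $X\in\Kk$ have flat coordinates $(x,y)$, and suppose that $\|n-\lam[dy]\|_X\ge\eps$ for all $n\in\Lam\setminus T$. Put $D=\partial_y-2\pi i\lam$. Let $\psi,\zeta,f_1,f_2\in L^2(M)$ satisfy $\psi\perp\Pk$ and
$$
D\psi=\partial_x\zeta+f_1,\qquad\partial_x\psi=-D\zeta+f_2
$$
as distributions away from the zeros. Then $\|\psi\|_2\le C(\Kk,\eps)(\|\zeta\|_2+\|f_1\|_2+\|f_2\|_2)$.
\end{lemma}

\begin{proof}
Normalize $\|\psi\|_2=1$ and let $\Delta=\|\zeta\|_2+\|f_1\|_2+\|f_2\|_2$. We show that $\Delta$ cannot be small. Implied constants depend only on $\Kk$.

Cover $\Kk$ by finitely many small open sets, on each of which a triangulation by saddle connections persists. Then $X$ has a triangulation with boundedly many triangles, whose sides and angles are bounded above and below. Also, the Hodge norm is comparable to the largest period over a basis of $H_1(M;\Z)$ made of cycles of bounded length in the dual graph.

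Two adjacent triangles develop onto a planar quadrilateral $Q$, which is star-shaped with respect to a disc of radius bounded below. Bogovskii's solution of the divergence equation \cite[Lemma III.3.1]{Ga} gives, by duality, the inequality
$$
\min_{c\in\C}\|\varphi-c\|_{L^2(Q)}\le C\|\nabla\varphi\|_{W^{-1,2}(Q)},
$$
where $W^{-1,2}$ is the dual of $W^{1,2}_0$. Apply it to $\varphi=e^{-2\pi i\lam y}\psi$. Multiplication by $e^{-2\pi i\lam y}$ turns $D$ into $\partial_y$, so the right side is $O(\Delta)$, uniformly in $\lam$.

Thus on each triangle $\psi$ is within $O(\Delta)$, in $L^2$, of a constant multiple of $e^{2\pi i\lam y}$. These multiples define a function $\widetilde\psi$ whose jumps across edges are $O(\Delta)$. Since $M$ is connected and has area one, $|\widetilde\psi|=1+O(\Delta)$. Continuing $y$ around a basis cycle gives $\exp(2\pi i\lam\oint dy)=1+O(\Delta)$. Hence $\|n-\lam[dy]\|_X=O(\Delta)$ for some $n\in\Lam$.

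If $\Delta$ is small in terms of $\eps$, then $n\in T$, and the constant form $n-\lam\,dy$ has coefficients $O(\Delta)$. So $\widetilde\psi\,\overline{e_n}$ varies by $O(\Delta)$ on each triangle, and therefore on $M$. This gives $|\langle\psi,e_n\rangle|=1+O(\Delta)$, which contradicts $\psi\perp\Pk$ when $\Delta$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{crit}]
Let $\|f\|_\Lip=1$ and $D=\partial_y-2\pi i\lam$. Define
$$
\Ek_k=\min_{w\in W^{1,2}(M)}\Bigl(\|f-Dw\|_2^2+16^{-k}\bigl(\|\partial_xw\|_2^2+\|w\|_2^2\bigr)\Bigr).
$$
The functional is coercive, so a minimizer $w$ exists. Clearly $\Ek_{k+1}\le\Ek_k\le1$. Put $\psi=f-Dw$ and write $\Ek_k=\|\psi\|_2^2+\Ek_k'$. Using $w$ as a competitor at the next step gives
\begin{equation}\label{drop}
\Ek_{k+1}\le\Ek_k-\tfrac12\Ek'_k.
\end{equation}
The Euler--Lagrange equation is
$$
\langle\psi,D\varphi\rangle=16^{-k}\bigl(\langle\partial_xw,\partial_x\varphi\rangle+\langle w,\varphi\rangle\bigr),\qquad\varphi\in W^{1,2}(M).
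$$
For $\varphi=e_m$ it says, since $f\perp e_m$, that a positive multiple of $\langle w,e_m\rangle$ vanishes. Hence $w\perp\Pk$ and $\psi\perp\Pk$.

The flat coordinates of $a_k\om$ are $x'=2^kx$ and $y'=2^{-k}y$. Put $D'=2^kD=\partial_{y'}-2\pi i2^k\lam$ and $\zeta=4^{-k}\partial_xw$. The Euler--Lagrange equation and the definition of $\psi$ give, respectively,
$$
D'\psi=\partial_{x'}\zeta-8^{-k}w,\qquad\partial_{x'}\psi=-D'\zeta+2^{-k}\partial_xf.
$$
Note that $2^k\lam[dy']=\lam\by$. If $k$ is good, Lemma~\ref{necas} yields $\|\psi\|_2^2\le C(\Ek_k'+4^{-k})$. Together with \eqref{drop} this gives
$$
\Ek_{k+1}\le(1-c)\Ek_k+4^{-k},\qquad c=c(\Kk,\eps)\in(0,\tfrac12].
$$
The $i$-th good integer is at least $i$, so iteration gives $\Ek_{N+1}\le2(1-c)^P$.

Finally, take the minimizer for $k=N+1$, and apply the spectral projection of the interval $I=[\lam-4^{-N},\lam+4^{-N}]$ to $f=\psi+Dw$. We get
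$\sigma_f(I)^{1/2}\le\|\psi\|_2+2\pi4^{-N}\|w\|_2\le(1+8\pi)\Ek_{N+1}^{1/2}$.
\end{proof}

\section{Good times: statement of the theorem and plan of the proof}

The vertical flow of $u_s\om$ is the flow along the vector $(-s,1)$ on $\om$, and the imaginary part of $u_s\om$ is $dy$ for all $s$. For $n\in\Lam$ write
$$
n^\parallel=\xi_n\bx+\xi_n'\by,\qquad\nu_n(s)=\xi'_n-s\xi_n.
$$
Thus $\nu_n(s)$ is the value of $n^\parallel$ on $(-s,1)$.

\begin{theorem}\label{tech}
The set of surfaces of genus $g$ and area one is a union of finitely many $\SL$-invariant sets $\Uk$ with the following property. There are constants $0<\delta<\eta<\kappa/100<1/100$ and $\eps,\gamma_0>0$, and a compact set $\Kk$, all depending only on $\Uk$. For $\om\in\Uk$ put
$$
r_N=2^{-\kappa N/8},\qquad\Lam_N=\{n\in\Lam:\ |n|_{r_N}\le2^{3\eta N}\}.
$$
Then there is $E_0\subset[0,1)$ with $\dim_HE_0\le1-\gamma_0$ such that, for $s\in[0,1)\setminus E_0$, $N\ge N_0(\om,s)$ and $|\lam|\le2^{\delta N}$, at least one of the following holds:
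\begin{enumerate}
\item[(a)] at least $\delta N$ integers in $[1,N]$ are $(\Kk,\eps)$-good for $(u_s\om,\lam)$;
\item[(b)] some $n\in\Lam_N\setminus T$ satisfies $|\nu_n(s)-\lam|\le1$;
\item[(c)] $\Lam_N$ contains two linearly independent vectors, not both in $T$.
\end{enumerate}
\end{theorem}

Alternatives (b) and (c) concern the original surface only, and will be excluded in Section 10 by a choice of $N$.

The sets $\Uk$ are constructed in Section 5. In Section 6 we regard the digits of $s$ as independent random variables and prove expansion estimates. In Section 7 we fix a rule which guesses $\lam$ from the digits seen so far, and show that most times are ``regular'' for this rule, with exponentially small probability of failure. In Section 8 we show that, if the guesses are accurate, a close approach of $\lam\by$ to $\Lam\setminus T$ at a regular time forces (b) or (c). In Section 9 we show that few rules suffice to guess every $\lam$ for which (a) fails.

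\section{Reduction}

Let $\Mk$ be an affine invariant submanifold. Let $\Nk\subset\Mk$ consist of the self-intersection set and of all $X$ for which some nonzero $v\in H_\Mk(X)$ has $\|v\|_{GX}$ independent of $G$. The set $\Nk$ is invariant. It is closed, as one sees by taking limits of unit vectors. By (F4) and the Oseledets theorem it has measure zero in $\Mk$. By (F1), it is a finite union of affine invariant submanifolds of smaller dimension.

Apply this construction to the components of the strata in genus $g$, then to the components of the resulting sets $\Nk$, and so on. The dimension drops at each step. Hence finitely many sets of the form $\Mk\setminus\Nk$ cover all surfaces of genus $g$, and it suffices to prove Theorem~\ref{tech} for $\Uk=\Mk\setminus\Nk$.

In Sections 6--9 we fix such a set $\Uk$, the function $V$ given by (F2), and a surface $\om\in\Uk$. Constants depend only on $\Uk$ unless stated otherwise. Since $H_\Mk$ is flat, along the orbit of $\om$ it is a fixed rational subspace of $H^1(M;\R)$ containing $T$.

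\section{Exponential estimates}

We begin with a drift argument of the kind used in \cite{EMMo,At}.

\begin{lemma}\label{circle}
There are $c,C>0$ such that $\Av_tF(X,v)\le C2^{-ct}V(X)F(X,v)$ for all $X\in\Uk$, nonzero $v\in H_\Mk(X)$, and $t\ge0$.
\end{lemma}

\begin{proof}
Fix $t_0>0$ with $\Av_{t_0}V\le V/2+b$, and let $\Phi=F\cdot(V+Q)^{1/2}$ with a large constant $Q$. Where $V>4b$, the Cauchy--Schwarz inequality and Lemma~\ref{super} give
$$
\Av_{t_0}\Phi\le F\cdot(3V/4+Q)^{1/2}\le\Bigl(\frac{3b+Q}{4b+Q}\Bigr)^{1/2}\Phi.
$$
The set $\{V\le4b\}$ is relatively compact in $\Uk$. By Lemma~\ref{super} and the definition of $\Nk$, on this set $\Av_{t_0}F\le\rho_0F$ with a constant $\rho_0<1$. There we obtain $\Av_{t_0}\Phi\le\rho_0(1+C/Q)^{1/2}\Phi$.

For large $Q$ we thus have $\Av_{t_0}\Phi\le\rho\Phi$ everywhere, with $\rho<1$. So $\Av_{t_0}^jF\le\rho^j\Phi$. The function $\Av_{t_0}^jF$ is an average of the functions $\Av_{t'}F$ with $t'\le jt_0$. By monotonicity, $\Av_tF\le\rho^j\Phi$ for $t\ge jt_0$.
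\end{proof}

Give $[0,1)$ the Lebesgue measure. Let $\Fk_k$ be the $\sigma$-algebra generated by the $4$-adic intervals of length $4^{-k}$. Put
$$
s_k=4^{-k}\lfloor4^ks\rfloor,\qquad\om_k=a_ku_{s_k}\om,\qquad V_k=V(\om_k),\qquad\sys_k=\min_{n\in\Lam\setminus\{0\}}\|n\|_k.
$$
Here $\|\cdot\|_k$ is the Hodge norm of $\om_k$. The same symbol denotes the operator norm on linear maps $T\to T^\perp$. All these objects are $\Fk_k$-measurable, and
\begin{equation}\label{normk}
\|n-\lam\by\|_k^2=4^{-k}\xi_n^2+4^k(\nu_n(s_k)-\lam)^2+\|n^\perp\|_k^2,\qquad\|\by\|_k=2^k.
\end{equation}

We have $\om_{k+1}=a_1u_{s'}\om_k$ for some $s'\in[0,1)$. So in one step the norm of a vector changes by a factor of at most $4$, and that of an operator by at most $16$. The value $V_k$ changes by a factor of at most $2^{d_0}$, for a constant $d_0$.

Also, $a_{j+\ell}u_s\om=a_\ell u_{s'}\om_j$, where $s'=4^j(s-s_j)$ is uniform in $[0,1)$ given $\Fk_j$. The matrix $u_{s'}$ is a bounded lower triangular matrix times the rotation by $-\arctan s'$, and $a_\ell Ga_{-\ell}$ remains bounded when $G$ is bounded and lower triangular. Consequently, for $\Phi=V$ or $\Phi=F(\cdot,v)$,
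\begin{equation}\label{compare}
\Ex[\Phi(\om_{j+\ell})\mid\Fk_j]\le C\,\Av_\ell\Phi(\om_j).
\end{equation}

\begin{prop}\label{tails}
There are $\kappa\in(0,1)$ and $C,V_*>1$ with the following property. Let $j\ge0$, $\ell\ge1$, let $v\in H_\Mk$ be nonzero, and let $\phi:T\to T^\perp$ be linear and nonzero. Given $\Fk_j$, each of the following events has probability at most $CV_j2^{-\kappa\ell}$:
\begin{enumerate}
\item[(i)] $V_i>V_*$ for all $i\in[j,j+\ell]$;
\item[(ii)] $\|v\|_{j+\ell}\le2^{\kappa\ell}\|v\|_j$;
\item[(iii)] $\|\phi\|_{j+\ell}\le2^{\kappa\ell}\|\phi\|_j$.
\end{enumerate}
Moreover, $\sys_j\ge C^{-1}V_j^{-2/\kappa}$.
\end{prop}

\begin{proof}
By (F2) and \eqref{compare}, there are an integer $p$ and $V_*>1$ such that $\Ex[V_{i+p}\mid\Fk_i]\le(V_i+V_*)/8$. Let $Y_m$ count the integers $0\le i<m$ with $V_{j+ip}\le V_*$. Then $4^mV_*^{-Y_m}V_{j+mp}$ is a supermartingale. Since $V\ge1$, the event $V_*^{Y_m}\le2^m$ has conditional probability at most $2^{-m}V_j$. Take $m=\lceil\ell/p\rceil$. Outside an event of conditional probability at most $2^{-\ell/p}V_j$, we get
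\begin{equation}\label{returns}
\#\{i\in[j,j+\ell):\ V_i\le V_*\}\ge c\ell.
\end{equation}
This proves (i) for small $\kappa$. Part (ii) follows, for small $\kappa$, from Lemma~\ref{circle}, \eqref{compare} and Markov's inequality.

For (iii), let $\bx_j,\by_j$ be the classes of the real and imaginary parts of $\om_j$, and put $w=\phi(\bx_j+s'\by_j)$ with $s'=4^j(s-s_j)$. The vector $2^\ell(\bx_j+s'\by_j)$ has norm one on $a_\ell u_{s'}\om_j$. Hence
$$
\|\phi\|_{j+\ell}\ge\tfrac14\,2^\ell\|w\|_{a_\ell u_{s'}\om_j}.
$$
By Lemma~\ref{gap}, the sequence $2^i\|w\|_{a_iu_{s'}\om_j}$ is non-decreasing, and it gains a factor $1+c$ whenever $V_{j+i}\le V_*$. So \eqref{returns} implies $\|\phi\|_{j+\ell}\ge\frac18\,2^{c'\ell}\|w\|_j$ with $c'>0$.

The component of $w$ along a suitable $\Fk_j$-measurable unit vector equals $\|\phi\|_j(\cos\vartheta+s'\sin\vartheta)$, for an $\Fk_j$-measurable angle $\vartheta$. Therefore the event $\|w\|_j\le t\|\phi\|_j$ has conditional probability $O(t)$. This gives (iii) when $\kappa\le\min(c'/2,1/p)$.

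Finally, take the least $\ell\ge1$ for which the bound in (i) is less than one. Then some continuation of the first $j$ digits reaches $\{V\le V_*\}$ within $\ell$ steps. There the norms of nonzero integer classes are bounded below. So $\sys_j\ge c4^{-\ell}\ge c'V_j^{-2/\kappa}$.
\end{proof}

\section{Regular times}

Fix the constants
$$
\beta=\frac{\kappa^2}{30g},\qquad\eta=\frac{\beta\kappa}{100},\qquad\eta_1=\frac{\eta\kappa}{10},\qquad K=\frac{2(d_0+1)}{\eta_1},\qquad c_1=\frac{\eta}{16(K+2)}.
$$
A {\em predictor} is a sequence of real functions $\lam_0,\dots,\lam_N$ of $s$ such that $\lam_k$ is $\Fk_k$-measurable. Fix a predictor. For an integer interval $[j,k]\subset[0,N]$ of length $\ell=k-j\ge1$, put $R=2^{\eta\ell}$ and
$$
\Sk_{j,k}=\bigl\{n\in\Lam:\ \|n-\lam_j\by\|_j\le10R,\ \|n^\perp\|_j\le2^{-\kappa\ell}\bigr\}.
$$
This set is $\Fk_j$-measurable.

\begin{defi}\label{atyp}
The interval $[j,k]$ is {\bf atypical} if $V_j\le2^{\beta\ell}$ and one of the following holds.
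\begin{enumerate}
\item[(A1)] $V_i>V_*$ for all $i\in[j,k]$.
\item[(A2)] Some $n\in(\Lam\cap H_\Mk)\setminus T$ with $\|n-\lam_j\by\|_j\le2^{\beta\ell}$ has $\|n^\perp\|_k\le2^{\kappa\ell}\|n^\perp\|_j$.
\item[(A3)] Some nonzero $\phi:T\to T^\perp$, whose graph is spanned by two vectors of $\Lam$ with $\|\cdot\|_j\le2^{\beta\ell}$, has $\|\phi\|_k\le2^{\kappa\ell}\|\phi\|_j$.
\item[(A4)] $\#\Sk_{j,k}\le R^{4/3}$, and some $n\in\Sk_{j,k}$ has $|\xi_n|\ge2^jR$ and $|\nu_n(s_k)-\lam_i|\le2^{1-i}$ for all $i\in[j,k]$.
\end{enumerate}
\end{defi}

\begin{lemma}\label{atyp-prob}
The event that $[j,k]$ is atypical belongs to $\Fk_k$. Its probability given $\Fk_j$ is at most $2^{-\eta\ell/8}$ if $\ell\ge\ell_0$, where $\ell_0$ depends only on $\Uk$.
\end{lemma}

\begin{proof}
Measurability is clear. Condition on an atom of $\Fk_j$ on which $V_j\le2^{\beta\ell}$. A ball of radius $2^{\beta\ell}$ contains at most $(1+2^{1+\beta\ell}/\sys_j)^{2g}\le C2^{6g\beta\ell/\kappa}$ points of $\Lam$. The candidates in (A2) and (A3) are determined by $\Fk_j$, and $n^\perp\in H_\Mk$ in (A2). By Proposition~\ref{tails} and a union bound, (A1)--(A3) have total probability at most
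$$
C\,2^{12g\beta\ell/\kappa}\,2^{\beta\ell}\,2^{-\kappa\ell}\le C2^{-\kappa\ell/2}.
$$

For (A4), fix $n\in\Sk_{j,k}$ with $|\xi_n|\ge2^jR$, and let $p=\lfloor\eta\ell/2\rfloor$. The function $\nu_n$ has slope $-\xi_n$. So the condition with $i=j$ confines $s_k$ to an interval of length $4\cdot4^{-j}/R\le4\cdot4^{-j-p}$. Hence $s$ lies in one of at most five atoms of $\Fk_{j+p}$.

On each of these atoms $\lam_{j+p}$ is constant. The condition with $i=j+p$ then confines $s_k$ to an interval of length $2^{2-j-p}/|\xi_n|\le8\cdot4^{-j}R^{-3/2}$. Also $|s-s_k|\le4^{-k}\le4^{-j}R^{-3/2}$. The conditional probability for this $n$ is therefore at most $45R^{-3/2}$. Summing over at most $R^{4/3}$ points gives $45\cdot2^{-\eta\ell/6}$.
\end{proof}

Let $L\ge K\ell_0$ be a large integer, to be chosen in Section 9 in terms of $\Uk$ alone.

\begin{defi}
A time $k\in[1,N]$ is {\bf regular} if there is no atypical interval $[i,j]\subset[0,k]$ with $k-i\ge L$ and $j-i\ge(k-i)/K$.
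\end{defi}

\begin{lemma}\label{vitali}
For $\varrho>0$, the probability that at least $\varrho N$ times are irregular is at most $2^{-(c_1\varrho-o_L)N}$. Here $o_L\to0$ as $L\to\infty$, and $o_L$ does not depend on $\om$, $N$ or the predictor.
\end{lemma}

\begin{proof}
Among the atypical intervals of length at least $L/K$, select disjoint ones $J_1,\dots,J_m$ greedily, in order of decreasing length. An interval which makes $k$ irregular meets a selected interval $J_a=[i_a,j_a]$ that is at least as long. Then $i_a\le k\le j_a+K|J_a|$. So the event in question implies $\sum|J_a|\ge\varrho N/(K+2)$.

By Lemma~\ref{atyp-prob} and successive conditioning, a prescribed family of such disjoint intervals is entirely atypical with probability at most $\prod2^{-\eta|J_a|/8}$. The sum over the families with total length at least $\varrho N/(K+2)$ is at most
$$
2^{-c_1\varrho N}\Bigl(1+\sum_{\ell\ge L/K}2^{-\eta\ell/16}\Bigr)^N.\qedhere
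$$
\end{proof}

\begin{lemma}\label{height}
If $L$ is large, there is $k_0=k_0(\om,L)\ge L$ such that every regular time $k\ge k_0$ satisfies
\begin{equation}\label{ht}
V_i\le2^{\eta_1(k-i)},\qquad\sys_i\ge2^{-\eta(k-i)/4}\qquad(0\le i\le k-L).
\end{equation}
In particular, $V_k\le V^*:=2^{(d_0+1)L}$.
\end{lemma}

\begin{proof}
Choose $L$ and $k_0$ so that $2^{d_0}V_*\le2^{\beta L/K}$ and $V_0\le2^{\beta k_0/K}$. Note that $\beta/K\le\eta_1/2$. Suppose that $V_i>2^{\eta_1(k-i)}$ with $i\le k-L$; then $V_i>V_*$. Let $i'$ be the least index such that $V>V_*$ at all times in $[i',i]$. Either $i'=0$ or $V_{i'}\le2^{d_0}V_*$. In both cases $V_{i'}\le2^{\beta(k-i')/K}$. Thus
$$
\eta_1(k-i)<d_0(i-i')+\tfrac12\eta_1(k-i'),
$$
which gives $i-i'>(k-i')/K$. Now $V_{i'}\le2^{\beta(i-i')}$, and $[i',i]$ is atypical by (A1). This contradicts regularity.

For the second bound, Proposition~\ref{tails} gives $\sys_i\ge C^{-1}2^{-\eta(k-i)/5}$, which suffices when $L$ is large.
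\end{proof}

\section{Following a resonance back in time}

The set $\{V\le V^*\}$ is relatively compact in $\Uk$, and $H_\Mk$ is flat and rational. We can therefore choose $\eps_0\in(0,8^{-L}]$ with two properties on this set: nonzero integer classes have norm at least $6\eps_0$, and integer classes outside $H_\Mk$ are at distance at least $\eps_0$ from $H_\Mk$.

Call $k$ {\em resonant} for $(s,\lam)$ if $V_k\le V^*$ and $\|n-\lam\by\|_k<\eps_0$ for some $n\in\Lam\setminus T$. Such a class $n$ lies in $H_\Mk$.

\begin{prop}\label{trace}
Let $L$ be large. Suppose that $k\ge k_0$ is regular, that it is resonant for $(s,\lam)$ with class $n$, and that $|\lam_i(s)-\lam|\le2^{-i}$ for all $i\le k$. Then one of the following holds:
\begin{enumerate}
\item[(b$'$)] $\|n-\lam\by\|\le6\cdot2^{\eta k}$ and $\|n^\perp\|\le2^{-\kappa k}$;
\item[(c$'$)] there are linearly independent $m_1,m_2\in\Lam$, not both in $T$, with $\|m_a\|\le2^{3\eta k}$ and $\|m_a^\perp\|\le2^{-\kappa k/4}\|m_a\|$ for $a=1,2$.
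\end{enumerate}
\end{prop}

\begin{proof}
We use the size of $L$ to absorb constants.

\smallskip
{\em Step 1: following the class $n$.} By \eqref{normk}, $|\xi_n|<\eps_02^k$ and $|\nu_n(s_k)-\lam|<2^{-k}$. Let $\ell$ be the least integer in $[L,k]$ such that $|\xi_n|\ge2^{k-\ell}2^{\eta\ell}$. If there is none, let $\ell=k$. The inequality fails at $L$. Put $j=k-\ell$.

By minimality, $2^{-i}|\xi_n|\le2\cdot2^{\eta(k-i)}$ for $j\le i\le k-L$. Since $|\nu_n(s_i)-\nu_n(s_k)|\le4^{-i}|\xi_n|$, for these $i$ we have
\begin{equation}\label{par}
\|n^\parallel-\lam\by\|_i\le2^{1-i}|\xi_n|+1\le5\cdot2^{\eta(k-i)}.
\end{equation}
We claim that also
\begin{equation}\label{perp}
\|n^\perp\|_i\le2^{-\kappa(k-i)}\qquad(j\le i\le k-L).
\end{equation}
For $i=k-L$ this holds because $4^L\eps_0\le2^{-L}$. If it holds at $i+1$, then $\|n^\perp\|_i\le4$. With \eqref{par} this gives
$$
\|n-\lam_i\by\|_i\le10\cdot2^{\eta(k-i)}\le2^{\beta(k-i)}.
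$$
The interval $[i,k]$ is not atypical, and $V_i\le2^{\beta(k-i)}$ by \eqref{ht}. So (A2) fails, and $\|n^\perp\|_i<2^{-\kappa(k-i)}\|n^\perp\|_k$. This proves \eqref{perp}.

If $j=0$, then \eqref{par} and \eqref{perp} give (b$'$). Assume from now on that $j>0$.

\smallskip
{\em Step 2: a rational plane close to $T$.} Let $R=2^{\eta\ell}$. We have $n\in\Sk_{j,k}$ and $|\xi_n|\ge2^jR$. Also $|\nu_n(s_k)-\lam_i|\le2^{1-i}$ for $i\le k$. Since (A4) fails for $[j,k]$, it follows that $\#\Sk_{j,k}>R^{4/3}$.

By \eqref{ht}, $\sys_j\ge R^{-1/4}$. So a line contains at most $21R^{5/4}<R^{4/3}$ points of $\Sk_{j,k}$. Taking differences, we find linearly independent $m,m'\in\Lam$ with
$$
\|m\|_j,\|m'\|_j\le20R,\qquad\|m^\perp\|_j,\|m'^\perp\|_j\le2^{1-\kappa\ell}.
$$
The area of their parallelogram at time $j$ is at least $\sys_j^2/2$. Hence a unit vector in their span has coefficients at most $40R^{3/2}$, and its component in $T^\perp$ has norm at most $160R^{3/2}2^{-\kappa\ell}$. The span is therefore the graph of a map $\phi:T\to T^\perp$ with
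\begin{equation}\label{phij}
\|\phi\|_j\le2^{-\kappa\ell/2}.
\end{equation}

We check that $\phi\ne0$. Otherwise $m,m'$ span $T$. Their intersection number $\iota=m\cdot m'$ is then, up to sign, the area of their parallelogram, so $0<|\iota|\le400R^2$. The class $\iota n^\parallel=(n\cdot m')m-(n\cdot m)m'$ is integral. So $\iota n^\perp$ is a nonzero integer class with norm at most $400R^22^{-\kappa\ell}<\sys_j$ at time $j$, which is impossible.

\smallskip
{\em Step 3: following the plane.} The area of the parallelogram on $m^\parallel,m'^\parallel$ is the same at all times, and is at most $400R^2$. Suppose that $i\le j$ and $\|\phi\|_i\le16$. Then the lattice $\Z m+\Z m'$ has covolume $O(R^2)$ at time $i$. The product of the lengths of a reduced basis is at most twice the covolume. By \eqref{ht}, this lattice has a basis with
\begin{equation}\label{basis}
\|m_1\|_i,\ \|m_2\|_i\le CR^2/\sys_i\le2^{3\eta(k-i)}.
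\end{equation}

We prove by downward induction that
\begin{equation}\label{phii}
\|\phi\|_i\le2^{-\kappa(k-i)/4}\qquad(0\le i\le j).
\end{equation}
If $j-i\le\kappa(k-i)/20$, then \eqref{phij} gives directly
$$
\log_2\|\phi\|_i\le4(j-i)-\kappa\ell/2\le5(j-i)-\kappa(k-i)/2\le-\kappa(k-i)/4.
$$
Suppose that $j-i>\kappa(k-i)/20$. As $K\ge20/\kappa$, the interval $[i,j]$ is not atypical. The induction hypothesis gives $\|\phi\|_i\le16$, so \eqref{basis} applies. Furthermore,
$$
\eta_1(k-i)\le3\eta(k-i)\le\beta(j-i).
$$
Thus $V_i\le2^{\beta(j-i)}$, and $\phi$ is one of the maps considered in (A3) for $[i,j]$. Since (A3) fails,
$\|\phi\|_i<2^{-\kappa(j-i)}\|\phi\|_j\le2^{-\kappa(k-i)/2}$. This proves \eqref{phii}.

At $i=0$, the estimates \eqref{basis} and \eqref{phii} give (c$'$).
\end{proof}

\section{Counting predictors and the conclusion of the proof of Theorem~\ref{tech}}

The constant $c_1$ does not depend on $L$. First choose $\delta\in(0,\eta)$ so small that
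\begin{equation}\label{entropy}
2^{\delta N}\sum_{i\le3\delta N}\binom Ni2^i\le2^{c_1N/10}\qquad\text{for all large }N.
\end{equation}
Then choose $L$ large enough for Sections 7 and 8, and such that $o_L\le c_1\delta/2$. This determines $V^*$ and $\eps_0$. Let $\eps=\eps_0/2$, and let $\Kk$ be the closure of $\{u_{s'}X:\ X\in\Uk,\ V(X)\le V^*,\ 0\le s'\le1\}$. We have $a_ku_s\om=u_{s'}\om_k$ with $\|u_{s'}\|\le2$. So a non-resonant time $k$ with $V_k\le V^*$ is $(\Kk,\eps)$-good for $(u_s\om,\lam)$.

A {\em code} consists of a number $\lam_0\in\eps_0\Z$ with $|\lam_0|\le2^{\delta N}+1$, and a word of length $N$ in the letters $+,-,*$ with at most $3\delta N$ letters other than $*$. By \eqref{entropy}, there are at most $2^{c_1N/8}$ codes when $N$ is large. A code defines a predictor as follows.
\begin{itemize}
\item If the $k$-th letter is $\pm$, put $\lam_k=\lam_{k-1}\pm\eps_02^{-k}$.
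\item If it is $*$, let $n$ be the point of $\Lam$ nearest to $\lam_{k-1}\by$ in the norm $\|\cdot\|_k$, and put $\lam_k=\nu_n(s_k)$. Ties are broken by a fixed enumeration of $\Lam$.
\end{itemize}

\begin{lemma}\label{code}
Let $|\lam|\le2^{\delta N}$, and suppose that all but at most $3\delta N$ times in $[1,N]$ are resonant for $(s,\lam)$. Then some code satisfies $|\lam_k(s)-\lam|\le\eps_02^{-k}$ for all $k\le N$.
\end{lemma}

\begin{proof}
Choose $\lam_0$ within $\eps_0$ of $\lam$, and proceed by induction. At a non-resonant time, one of the two signs halves the bound on the error. At a resonant time $k$ with class $n$, use the letter $*$. We have $\|n-\lam_{k-1}\by\|_k<3\eps_0$ and $\sys_k\ge6\eps_0$, so $n$ is the nearest lattice point. By \eqref{normk}, $|\nu_n(s_k)-\lam|<\eps_02^{-k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tech}]
Let $E^{(N)}$ be the set of $s$ for which either the zero predictor has at least $\delta N$ irregular times, or the predictor of some code has at least $N/4$ irregular times. By Lemma~\ref{vitali}, for large $N$ its measure is at most
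$$
2^{-c_1\delta N/2}+2^{c_1N/8}\,2^{-(c_1/4-c_1\delta/2)N}\le2\cdot2^{-c_1\delta N/2}.
$$
It is a union of intervals of length $4^{-N}$. Hence $E_0=\limsup_NE^{(N)}$ has Hausdorff dimension at most $1-\gamma_0$, with $\gamma_0=c_1\delta/4$.

Let $N$ be large, $s\notin E^{(N)}$ and $|\lam|\le2^{\delta N}$. Suppose that (a) fails. By Lemma~\ref{height} for the zero predictor, at most $\delta N+k_0\le2\delta N$ times have $V_k>V^*$. So at most $3\delta N$ times are non-resonant. Take the code given by Lemma~\ref{code}. It has fewer than $N/4$ irregular times, so some $k\in[N/2,N]$ is both regular and resonant. Apply Proposition~\ref{trace} at this time.

Since $2^{-\kappa k/4}\le r_N$, alternative (c$'$) implies (c). In case (b$'$) we have $\|n\|\le2^{\delta N}+6\cdot2^{\eta N}\le2^{3\eta N}$ and $\|n^\perp\|\le r_N$, so $n\in\Lam_N\setminus T$. By \eqref{normk}, $|\nu_n(s)-\lam|\le2^{-k}+4^{-k}|\xi_n|\le1$. Thus (b) holds.
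\end{proof}

\section{Derivation of the upper bounds in Theorem~\ref{main} from Theorem~\ref{tech}}

Rotating $\om$ does not change $\Uk$, $q_1$ or $q_2$. Eight rotations therefore reduce the problem to the directions of the vectors $(-s,1)$, $s\in[0,1)$. In this section $\sigma_f$ refers to the vertical flow of $u_s\om$. It differs from the unit speed flow by a constant time change with ratio in $[1,\sqrt2]$. Constants $C$ may now depend on $\om$ and $s$.

We claim that, for $s$ outside $E_0$ and a further set of dimension zero, all large integers $N^*$ satisfy the following. With $\rho=2^{-\kappa N^*/16}$,
\begin{equation}\label{goal}
\sigma_f([\lam-4^{-N^*},\lam+4^{-N^*}])\le Cq_2(\rho)^{-c_0\delta}\|f\|^2_\Lip\quad\text{for }f\perp\Pk,\ |\lam|\le q_1(\rho)^{\delta/2}.
\end{equation}
It suffices to find $N\le N^*$ such that $q_2(\rho)\le C2^N$ and such that (b) and (c) fail at scale $N$ for these $\lam$. Indeed, $N$ then tends to infinity with $N^*$, and $|\lam|\le2^{\delta N}$. So (a) holds, and Proposition~\ref{crit} gives \eqref{goal}.

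If $T$ is rational, $\|n^\perp\|$ is bounded below on $\Lam\setminus T$. Then $\Lam_N\subset T$ for large $N$, and $N=N^*$ works. Assume from now on that $T$ is not rational.

\subsection{Choice of the scale}
Let $\Gamma_N$ be the real span of $\Lam_N$. Since $\dim T=2$, the exterior product of three vectors from $\Lam_N\cup\Lam_{N+1}$ has norm $O(2^{9\eta N}r_N)$. This tends to zero and the product is integral. Therefore
\begin{equation}\label{dim2}
\dim(\Gamma_N+\Gamma_{N+1})\le2\qquad\text{for large }N.
\end{equation}
If $\dim\Gamma_N=2$, expand a vector $v\in\Gamma_N$ in two independent elements of $\Lam_N$. The area of their parallelogram is bounded below, so for large $N$,
\begin{equation}\label{angle}
\|v^\perp\|\le C2^{6\eta N}r_N\|v\|\le2^{-\kappa N/16}\|v\|\qquad(v\in\Gamma_N).
\end{equation}
The same bound clearly holds if $\dim\Gamma_N\le1$.

Call $N$ {\em clean} if $\dim\Gamma_N\le1$. There are infinitely many clean integers. Otherwise, by \eqref{dim2}, $\Gamma_N$ would eventually be a fixed rational plane, and this plane would be $T$ by \eqref{angle}.

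Let $N$ be the largest clean integer not exceeding $N^*$. Then (c) fails at scale $N$. We assert that
\begin{equation}\label{clean}
q_2(\rho)\le C2^N,\qquad|v|_\rho=\|v\|\ \text{ for }v\in\Gamma_N.
\end{equation}
If $N=N^*$, this follows from $q_2(\rho)\le C/\rho$ and \eqref{angle}. If $N<N^*$, then \eqref{dim2} gives $\Gamma_N\subset\Gamma_{N+1}=\dots=\Gamma_{N^*}$. By \eqref{angle} at $N^*$, we have $|v|_\rho=\|v\|$ on this plane. The plane is not $T$, and it is spanned by two integer classes of norm at most $2^{3\eta(N+1)}$. This proves \eqref{clean}.

\subsection{Excluding alternative (b)}
List the distinct lines among the spaces $\Gamma_N$ in order of first appearance, at $N_1<N_2<\cdots$. Let $p_i\in\Lam_{N_i}$ be a primitive generator of the $i$-th line. The sequence $2^{3\eta N}r_N$ decreases, and $p_{i+1}\notin\Lam_{N_i}$. Hence $\|p_{i+1}\|>2^{3\eta N_i}\ge2^{3\eta i}$.

Since $\|p_i^\perp\|\le1$, the set of $s\in[0,1)$ with $|\nu_{p_i}(s)|\le\|p_i\|^{1/2}$ is an interval of length $O(\|p_i\|^{-1/2})$. These lengths decay exponentially. So the points lying in infinitely many of the intervals form a set of dimension zero. For every other $s$,
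$$
\|p_i\|\le C+\nu_{p_i}(s)^2\qquad\text{for all }i.
$$

Suppose that (b) holds at the clean scale $N$, with $|\lam|\le q_1(\rho)^{\delta/2}$. Then $n$ is a nonzero integer multiple of some $p_i\in\Gamma_N\setminus T$, and $|\nu_{p_i}(s)|\le|\lam|+1$. By \eqref{clean},
$$
q_1(\rho)\le\|p_i\|\le C+(|\lam|+1)^2\le Cq_1(\rho)^\delta.
$$
This is false for large $N^*$. The claim \eqref{goal} follows.

\subsection{End of the proof}
Given a small $r$, choose $N^*$ with $4^{-N^*-1}<2r\le4^{-N^*}$. The factor $2$ accounts for the time change. Then $\rho\le r^{\kappa/64}$. As $q_1(\rho)\to\infty$, the estimate \eqref{goal} eventually covers any bounded set of frequencies. This gives the upper bound in \eqref{loc}.

For $|\lam|>q_1(\rho)^{\delta/2}$, formula \eqref{moment} and Chebyshev's inequality give
$$
\sigma_f([\lam-1,\lam+1])\le C\lam^{-2}\|f\|_\Lip^2\le Cq_1(\rho)^{-\delta}\|f\|_\Lip^2.
$$
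Together with \eqref{goal} and $q_1\le q_2$, this gives the upper bound in \eqref{glob}. Radii bounded away from zero are absorbed in $C$. We may take for $\gamma$ the minimum of $\gamma_0$, $\kappa/64$, $\delta$ and $c_0\delta$ over the finitely many sets $\Uk$. \qed

\section{Lower bounds and proofs of the corollaries}

We return to the unit speed flow in a direction $\theta$, and write $\nu(n)=n^\parallel(Z_\theta)$.

\begin{lemma}\label{quasi}
Let $n\in\Lam\setminus T$ and $|n|_r\le q$. There are $f\perp\Pk$ with $\|f\|_\Lip=1$, and $\lam$ with $|\lam-\nu(n)|\le Cq^2r$, such that $\sigma_f([\lam-r,\lam+r])\ge C^{-1}q^{-6}$. Here $C=C(\om)$.
\end{lemma}

\begin{proof}
Note that $q$ is bounded below in terms of $\om$. Represent the classes $v\in T^\perp$, linearly in $v$, by smooth closed forms $\varphi_v$ vanishing near the zeros of $\om$. Put
$$
e(p)=\exp\Bigl(2\pi i\int_{p_0}^p(n^\parallel+\varphi_{n^\perp})\Bigr),\qquad f=e-\Pi e.
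$$
Then $\|e\|_\Lip\le Cq$. Since $\Pi$ commutes with the flow,
\begin{equation}\label{approx}
\|(Z_\theta-2\pi i\nu(n))f\|_2\le\|(Z_\theta-2\pi i\nu(n))e\|_2\le C\|n^\perp\|\le Cqr.
\end{equation}

Next we bound $\|f\|_2$ from below. A basis $m_1,\dots,m_d$ of $\Lam\cap T$, where $0\le d\le2$, defines an affine map $\mathfrak p=(e_{m_1},\dots,e_{m_d})$ to the torus $\mathbb T^d$. Its differential is onto. It sends area to Haar measure, because the $e_m$ are orthonormal; in particular it is surjective. The projection $\Pi$ is the conditional expectation with respect to $\mathfrak p$, so $\Pi e=\Psi\circ\mathfrak p$. As $\Pi$ commutes with $\partial_x,\partial_y$ and does not increase $L^\infty$ norms, $\Psi$ is Lipschitz and $\|f\|_\Lip\le Cq$.

If $\sup|f|<1$, then $\Psi$ has no zeros, and $e$ is homotopic to $\Psi\circ\mathfrak p$ as a map to $\C\setminus\{0\}$. This would give $n\in\mathfrak p^*H^1(\mathbb T^d;\Z)\subset T$. Hence $\sup|f|\ge1$. So $|f|\ge1/2$ on a ball of radius $c/q$, and $\|f\|_2\ge c/q$.

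By \eqref{moment} and \eqref{approx}, half of the mass of $\sigma_f$ lies within $Cq^2r$ of $\nu(n)$. Cover this range by $Cq^2$ intervals of radius $r$. One of them has mass at least $cq^{-4}$. It remains to normalize $f$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{main}]
Lemma~\ref{quasi} gives the lower bound in \eqref{glob} in every direction. For \eqref{loc}, let $q=q_2(r)$ be attained by $n_1\notin T$ and $n_2$. We look for $n\in\Lam\setminus T$ with
\begin{equation}\label{low}
|n|_r\le Cq^2,\qquad|\nu(n)|\le B_1(\om).
\end{equation}
If $\Lam\cap T=\{0\}$, consider the classes $j_1n_1+j_2n_2$ with $0\le j_1,j_2\le\lceil q\rceil$. The values of $\nu$ on them lie in an interval of length $2q\lceil q\rceil$. Two of these values differ by at most $2$, and the difference of the two classes satisfies \eqref{low}.

Otherwise, fix a nonzero $m\in\Lam\cap T$, and add to $E$ the two directions with $\nu(m)=0$. Subtracting a suitable multiple of $m$ from $n_1$ gives \eqref{low}, with $B_1=\|m\|$ and $C=C(\om,\theta)$.

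Lemma~\ref{quasi} now provides an interval of radius $r$ and mass at least $cq^{-12}$, whose center satisfies $|\lam|\le B_1+Cq^4r$. If $Cq^4r\le1$, we are done, provided that $B_0\ge B_1+1$.

If $Cq^4r>1$, use a fixed nonzero Lipschitz function $f\perp\Pk$. By \eqref{moment}, half of the mass of $\sigma_f$ lies in $[-B_0,B_0]$ when $B_0=B_0(\om)$ is large. Hence $\varpi_\theta(r,B_0)\ge cr\ge c'q^{-12}$. Theorem~\ref{main} is proved.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-iff}]
The bounds on the exponents follow by taking logarithms in Theorem~\ref{main}. Under \eqref{dioph},
$$
|n|_r\ge\max\{\|n\|,c\|n\|^{-\tau}/r\}\ge c'r^{-1/(1+\tau)}\qquad(n\in\Lam\setminus T).
$$
So on any surface \eqref{dioph} implies \eqref{holder} for $\theta\notin E$, with $\alpha=\gamma^2/(1+\tau)$. In particular (iii) implies (ii), which implies (i).

If (i) holds with exponent $\alpha$, the lower bound in \eqref{glob} gives $q_1(r)\ge cr^{-\alpha/6}$. For $n\in\Lam\setminus T$ take $r=\|n^\perp\|/\|n\|$. Then $\|n\|=|n|_r\ge c(\|n\|/\|n^\perp\|)^{\alpha/6}$, which is (iii).
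\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-ex}]
Let $U$ be a subspace defined over a real number field of degree $d$, by equations whose coefficients are algebraic integers. If $n\in\Lam\setminus U$, one of these linear forms takes at $n$ a nonzero value, which is an algebraic integer with conjugates $O(\|n\|)$. This gives Liouville's inequality $\operatorname{dist}(n,U)\ge c\|n\|^{1-d}$. With $U=T$ it proves the last assertion, and by (F3) it proves (i).

For (ii), work in a period chart of the support of the measure, with $U$ as in (F3). We check \eqref{dioph} with $\tau=2g$. Liouville's inequality handles the classes $n\notin U$, and nothing remains if $U=T$. If $\dim U>2$, then by (F1) the distribution of $T$ in the Grassmannian of planes in $U$ is absolutely continuous. Fix a Euclidean norm. For a nonzero $n\in\Lam\cap U$, the planes with $\operatorname{dist}(n,T)\le\|n\|^{-2g}$ have volume $O(\|n\|^{-2g-1})$. This is summable over $\Lam$, and the Borel--Cantelli lemma applies.
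\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-mix}]
Strichartz's estimate, see \cite[Theorem 3.1]{La}, says that a measure $\sigma$ with $\sigma(I)\le C_1|I|^\alpha$ for all intervals $I$ satisfies
$$
\frac1R\int_0^R|\widehat{\varphi\sigma}(t)|^2dt\le CC_1R^{-\alpha}\|\varphi\|^2_{L^2(\sigma)}.
$$
The first inequality follows from this, \eqref{holder} and the spectral theorem.

Let $S_R(p)$ be the twisted integral in the second inequality. By \eqref{holder} and a dyadic decomposition,
$$
\|S_R\|_2^2\le\int\min\{R^2,|\lam'-\lam|^{-2}\}\,d\sigma_f(\lam')\le CR^{2-\alpha}.
$$
Rotate $\om$ so that $\theta$ is vertical. For almost every $\theta$, Masur's logarithm law \cite{Ma} implies that the length of the shortest saddle connection on $a_t\om$ is at least $2^{-o(t)}$. Let $\epsilon=\alpha/5$ and $2^t=R^{1+\epsilon}$, with $R$ large. On $a_t\om$ the orbit segment of $p$ has length $R^{-\epsilon}$, far less than any saddle connection. So it lies well inside an embedded flat disc or cone, and it is a side of an embedded square with no zero in its interior.

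On $\om$ this square is a rectangle of height $R$ and width $R^{-1-2\epsilon}$. Its bottom part of height $R^{1-\epsilon}$ has area $R^{-3\epsilon}$. Almost everywhere on that part, $|S_R|\ge|S_R(p)|-3R^{1-\epsilon}$. Therefore
$$
|S_R(p)|\le3R^{1-\epsilon}+R^{3\epsilon/2}\|S_R\|_2\le CR^{1-\alpha/5}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-all}]
As in the proof of Lemma~\ref{quasi}, $\Pi$ preserves Lipschitz functions, so these are dense in $\Pk^\perp$. Continuity of the spectrum follows from \eqref{glob}, because $q_1(r)\to\infty$. If $T$ is rational, then $q_2(r)\ge c/r$. Otherwise there are infinitely many clean $N$, and for them $q_2(r_N)>2^{3\eta N}=r_N^{-24\eta/\kappa}$. Applying \eqref{loc} with $r=r_N^{1/\gamma}$ completes (i).

For (ii), fix $j\ge1$. Consider the surfaces for which there are $r<1/j$ and linearly independent $n,n'\in\Lam$ with $|n|_r,|n'|_r<r^{-1/j}$. They form an open set. It is dense, because it contains all rescaled square-tiled surfaces. In a period chart, each condition $n\in T$ with $n\ne0$ defines a closed nowhere dense set. So the surfaces which lie in all our open sets and have $\Lam\cap T=\{0\}$ form a residual set. They have $\chi_2=0$. The remaining assertions follow from (i) and the lower bound in \eqref{loc}.
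\end{proof}

\begin{remark}
The theorem of \cite{BS1} concerns frequencies bounded away from zero. This restriction does not restore the H\"older property when $\Lam\cap T=\{0\}$ and $\chi_2=0$. By the Borel--Cantelli lemma, almost every $\theta$ satisfies $|\nu(n)|\ge c\|n\|^{-2g}$ for all nonzero $n\in\Lam$ with $\|n^\parallel\|\ge\|n\|/2$. Take a sequence $r\to0$ with $q_2(r)=r^{-o(1)}$. A suitable multiple $n'$ of the class in \eqref{low} then has $\nu(n')\in[2,4]$ and $|n'|_r=r^{-o(1)}$. By Lemma~\ref{quasi}, the H\"older estimate fails on $[1,5]$.
\end{remark}

\end{document}
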